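# Onsager's Conjecture for Compressible Ideal Magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma<1/3$ we construct weak solutions $(\rho,v,B)\in C^\gamma(\mathbb R\times\mathbb T^3)$ of the barotropic compressible ideal MHD equations with strictly decreasing energy and nonconstant cross-helicity. There is no vacuum, and the magnetic field vanishes nowhere and has nonzero helicity. Energy and cross-helicity are conserved for $\gamma>1/3$, so the exponent is sharp. The result follows from an h-principle, which also gives prescribed energy profiles and global solutions for large analytic data. We perturb by Lagrangian displacement fields, following the work of Giardi and Székelyhidi on the incompressible system. The free pressure of that system is replaced by a compression of the fluid, and the stress is prepared by a local corrector made of travelling waves.

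## 1. Introduction

A compressible, inviscid and perfectly conducting fluid is described by its density $\rho$, velocity $v$ and magnetic field $B$. In the barotropic case they satisfy

$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho v)=0,\\
\partial_tB+\operatorname{curl}(B\times v)=0,\qquad \operatorname{div}B=0,\\
\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v-B\otimes B)+\nabla P=0,\qquad P=p(\rho)+\tfrac12|B|^2 .
\end{cases}\tag{cMHD}
$$

We work on $\mathbb R\times\mathbb T^3$, with $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ and $(\operatorname{div}S)^i=\partial_jS^{ij}$. The pressure law $p$ is real analytic on $(0,\infty)$ with $p'>0$, which includes the polytropic and isothermal laws. A weak solution is a bounded continuous triple with $\inf\rho>0$ that satisfies (cMHD) in distributions.

Smooth solutions conserve the energy, the cross-helicity and, when $B$ has zero mean, the magnetic helicity:

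$$
\mathcal E=\int\tfrac12\rho|v|^2+\Pi(\rho)+\tfrac12|B|^2,\qquad
\mathcal H^\times=\int v\cdot B,\qquad
\mathcal H^{\rm mag}=\int B\cdot\operatorname{curl}^{-1}B .
$$

Here $\rho\Pi'-\Pi=p$, and all integrals are over $\mathbb T^3$. Our main result is as follows.

**Theorem 1.1 (Main Theorem).** *For every $0<\gamma<1/3$ there is a weak solution $(\rho,v,B)\in C^\gamma(\mathbb R\times\mathbb T^3)$ of (cMHD) whose energy is strictly decreasing and whose cross-helicity is not constant. Its magnetic field has zero mean, vanishes nowhere, and has constant nonzero helicity.*

This is a special case of an approximation theorem. A *state* is a smooth triple $U=(\rho,v,B)$ with $\inf\rho>0$ that solves the first two lines of (cMHD). A function is *Gevrey* if its derivatives of each order $n\ge0$ are uniformly bounded by $K^{n+1}n!^2$ for some $K$.

**Theorem 1.2 (h-principle).** *Let $\bar U$ be a Gevrey state with $\inf|\bar B|>0$ and with $\int\bar\rho\bar v$ independent of time. Let $0<\gamma<1/3$ and $\epsilon>0$.*

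*(a) There is $e_*\ge0$, depending only on $\bar U$ and $p$, and equal to zero if $\bar U$ solves (cMHD), with the following property. For every Gevrey function $e(t)$ with $\inf(e-\mathcal E(\bar U))>e_*$ there is a weak solution $U\in C^\gamma$ with $\mathcal E(U)=e$.*

*(b) If $\bar U$ solves (cMHD) outside a closed set of times $\mathcal T$, there is a weak solution $U\in C^\gamma$ that equals $\bar U$ whenever $\operatorname{dist}(t,\mathcal T)>\epsilon$.*

*In both cases, at every time,*

$$
\|\rho-\bar\rho\|_0+\|B-\bar B\|_0+\|\rho v-\bar\rho\bar v\|_{H^{-1}}+|\mathcal H^\times(U)-\mathcal H^\times(\bar U)|<\epsilon .\tag{1.1}
$$

*The fields $B$ and $\bar B$ have the same mean. If this mean is zero, they have the same helicity.*

**Corollary 1.3.** *Let $0<\gamma<1/3$.*

*(i) Every real analytic initial datum with $\rho>0$, $\operatorname{div}B=0$ and $B$ nowhere zero has a global weak solution in $C^\gamma$.*

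*(ii) Some $C^\gamma$ initial data, with nonzero magnetic helicity, have infinitely many solutions in $C^\gamma$ with strictly decreasing energy.*

### 1.1. Context

Onsager [24] predicted that $1/3$ is the critical Hölder exponent for energy conservation in an ideal fluid. For the incompressible Euler equations, conservation above $1/3$ was proved in [6], and its failure below $1/3$ in [18, 3].

The conservative half extends to (cMHD), as it does to general systems of conservation laws [17]. We recall the argument. Write the system as $\partial_tW+\operatorname{div}F(W)=0$ with $W=(\rho,\rho v,B)\in C^\gamma$, and let $W_\ell$ be a spatial mollification. Then $F(W)_\ell-F(W_\ell)=O(\ell^{2\gamma})$, $\nabla W_\ell=O(\ell^{\gamma-1})$ and $\operatorname{div}B_\ell=0$. The term $\operatorname{div}F(W_\ell)$ changes neither $\mathcal E(W_\ell)$ nor $\mathcal H^\times(W_\ell)$, so their time derivatives are $O(\ell^{3\gamma-1})$. Both quantities are therefore conserved when $\gamma>1/3$. Theorem 1.1 shows that this threshold is sharp for magnetic fields with nontrivial helicity.

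We do not treat the endpoint $\gamma=1/3$, magnetic null points, or the non-barotropic system. The dissipation in Theorem 1.1 concerns the total energy, and no local energy inequality is claimed. The solutions in Corollary 1.3(i) need not dissipate energy.

### 1.2. Overview of the mathematical literature

For incompressible ideal MHD, genuinely three-dimensional non-conservative solutions were first constructed in [1, 10]. Enciso, Peñafiel-Tomás and Peralta-Salas [9] obtained Hölder solutions with nonzero helicity by keeping the induction equation exact throughout the iteration. Giardi and Székelyhidi reached the exponents $1/5^-$ [13] and then $1/3^-$ [14]. Those solutions do not solve (cMHD), because their pressure is a Lagrange multiplier unrelated to $\rho$ and $B$.

For the compressible Euler equations, which are the case $B\equiv0$, Giri and Kwon [15] constructed continuous entropy solutions, and Mao and Qu [21] recently proved an Onsager-type theorem. For compressible MHD, bounded non-unique solutions are known for planar flows with a perpendicular magnetic field [11, 19]. Weak solutions of the hypo-dissipative system are constructed in [20]. To our knowledge, no continuous non-conservative solution of (cMHD) with nonzero magnetic helicity was known, for any Hölder exponent.

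From [14] we take the following:

- perturbations generated by Lagrangian displacement fields, a notion going back to [23];
- charts adapted to both the velocity and the magnetic field;
- approximate antiderivatives along the flow;
- the estimate of the principal flow through scalar transport, including the cancellation of its first variation.

Rewriting the stress in advance by a linear corrector is due to Giri and Radu [16]. We also use Moser's path method [22] and, in the first step only, Mikado profiles [8]. Travelling profiles with a temporal corrector appear in a different setting in [4].

The ingredients added here are the compression of Proposition 5.1, the local separation of Proposition 5.2, and a Gevrey calculus that removes the need to mollify the iterates. All estimates used in the construction are proved below.

### 1.3. Organization of the paper

Section 2 describes the mechanism, and Section 3 states the iterative step. Sections 4–6 prove that step, and Section 7 deduces the theorems. The appendices contain the calculus of derivative classes and the identities for deformations. They depend only on Section 3.1 and may be read first.

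## 2. Overview of the Proof

### 2.1. Partial relaxation

Let $\mathcal M(U)$ denote the left-hand side of the momentum equation. We construct states $U_q$ with $\mathcal M(U_q)=\operatorname{div}R_q$, where $R_q$ is symmetric and tends to zero. Each state is the pushforward of the previous one by a time-dependent diffeomorphism. The continuity and induction equations therefore hold exactly at every stage.

### 2.2. Heuristics on the exponents

Suppose that $R$ has size $\delta$ and spatial frequency $\lambda$. We displace the fluid by a shear wave of frequency $r\lambda$. Its phase is constant along $B$ and advances at a rate $\omega$ along the flow. The velocity increment has size $\delta^{1/2}$, so the displacement has size $\delta^{1/2}/\omega$.

The two main errors are

$$
\frac{\delta^{1/2}\omega}{r\lambda}\qquad\text{and}\qquad \delta\Big(\frac{\lambda\delta^{1/2}}{\omega}\Big)^2 .
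$$

For $\omega=\lambda\delta^{1/2}r^{1/3}$ both equal $\delta r^{-2/3}$. This is the scaling of $C^{1/3}$.

### 2.3. The pressure

The wave changes the magnetic pressure by $B\cdot b$, where $b$ is the magnetic increment. This term is linear in the perturbation and is much larger than $\delta$. There is no free pressure to absorb it. However, up to a small error it is the divergence of a very small vector field. It also varies slowly along the flow compared with fast magnetosonic waves of the same spatial frequency. It can therefore be balanced by compressing the fluid, at a negligible cost in inertia.

### 2.4. The corrector

Waves attached to different charts or directions need disjoint supports. In [16, 14] this is achieved by profiles that depend on time alone. In a compressible fluid the resulting forcing would contain spatial frequencies that resonate with sound. We use instead profiles that travel slowly in a Lagrangian coordinate, one colour of charts at a time. Their forcing has high spatial frequency and is removed by a local finite expansion.

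## 3. Inductive Scheme

### 3.1. Derivative classes

For a state $U$ put

$$
h=B/\rho,\qquad D_t=\partial_t+v\cdot\nabla,\qquad D_B=h\cdot\nabla .
$$

The state equations say exactly that $D_t$ and $D_B$ commute and preserve the measure $\rho\,dx\,dt$. A diffeomorphism $Y(t,x)=(t,Y_t(x))$ pushes forward this measure and these two vector fields, and so produces a new state $Y_*U$.

A *deformation* is a finite composition of time-one maps of spatial vector fields $\xi_s(t,x)$, $0\le s\le1$, with $t$ as a parameter. We call $\xi_s$ a Lagrangian displacement field (LDF).

We write $\partial$ for any of $\partial_t,\partial_1,\partial_2,\partial_3$. Given *rates* $1\le\nu\le\mu\le\lambda$, the *frame* of $U$ consists of the vector fields

$$
\lambda^{-1}\partial,\qquad \mu^{-1}D_t,\qquad \nu^{-1}D_B .
$$

Let $|f|_n$ be the supremum of $|X_1\cdots X_nf|$ over all points and all choices of $X_i$ in the frame. Tensors are treated componentwise. We write

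$$
f\in\mathcal C(A)\qquad\text{if}\qquad |f|_n\le AK^{n+1}n!^2\quad\text{for all }n\ge0 .
$$

The constant $K$ may change from line to line. It depends only on $p$, on the fixed exponents and expansion orders, and on the constants in the hypotheses. It never depends on rates, amplitudes or $q$. The same convention applies to $O(\cdot)$. In formulas, $\mathcal C(A)$ also denotes an unspecified element of the class.

A state has *type* $(\lambda,\mu,\nu)$ if

$$
\rho,|B|\ge K^{-1},\qquad U\in\mathcal C(1),\qquad \partial v\in\mathcal C(\mu),\qquad \partial\rho,\partial B\in\mathcal C(\nu).\tag{3.1}
$$

Types and classes are preserved when the rates increase. By Lemma A.1, amplitudes multiply under products, and the operators $\partial$, $D_t$, $D_B$ multiply them by $\lambda$, $\mu$, $\nu$ respectively.

In every application below, the increments of $\rho$ and $B$ tend uniformly to zero as the parameter $\Lambda$ tends to infinity. We always assume that they are small enough to preserve the lower bounds in (3.1).

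### 3.2. Inductive assumptions and iterative proposition

Let $M$ and $C_*$ be the absolute constants of Section 4.2. Given $\gamma<1/3$, fix $\beta\in(\frac14,\frac13)$ and $0<\iota\le\frac13-\beta$ with $\gamma<\beta/(1+\iota)$. For a large integer $\Lambda$ set

$$
\begin{gathered}
\delta_q=\Lambda^{-(1+\iota)^q},\qquad r_q=\delta_q^{-\iota/(2\beta)},\qquad \lambda_q=\Lambda^{11}\delta_q^{-1/(2\beta)},\\
\mu_q=\lambda_q\delta_q^{1/2}r_q^{1/3},\qquad \nu_q=\mu_q/r_q,\qquad \Gamma_q=r_q^{(1/3-\beta)/(2M+2)} .
\end{gathered}
$$

Since $r_q\le\delta_q^{-1/6}$, these satisfy

$$
\begin{gathered}
\lambda_{q+1}=r_q\lambda_q,\qquad \delta_{q+1}=r_q^{-2\beta}\delta_q,\qquad r_{q+1}=r_q^{1+\iota},\\
\mu_q\le\lambda_q/r_q,\qquad \nu_q\ge\Lambda^{11},\qquad \delta_q\mu_q\ge1,\qquad \lambda_q\le\delta_q^{-13}.
\end{gathered}\tag{3.2}
$$

We assume that $\mathcal M(U_q)=\operatorname{div}R_q$ with $R_q$ symmetric, and that

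$$
\rho_q,|B_q|\ge K_0^{-1},\qquad |U_q|\le K_0 .\tag{3.3}
$$

In the frame of $U_q$ at rates $(\lambda_q,\mu_q,\nu_q)$ we assume, for all $n\ge0$,

$$
|U_q|_{n+1}\le n!^2,\quad |\partial v_q|_n\le\mu_qn!^2,\quad |\partial(\rho_q,B_q)|_n\le\nu_qn!^2,\quad |R_q|_n\le\delta_qn!^2 .\tag{3.4}
$$

**Proposition 3.1 (The iterative step).** *Given $K_0$ and $K_1$, the following holds for all large $\Lambda$ and all $q\ge0$. Let $(U_q,R_q)$ be as above, and let $\mathcal T$ be a closed set containing the time support of $R_q$. Let $\vartheta(t)\ge C_*\delta_q$ satisfy $|\vartheta^{(n)}|\le K_1^{n+1}n!^2\mu_q^n\delta_q$ for all $n\ge0$.*

*Then there are a deformation $U_{q+1}$ of $U_q$ and a symmetric $R_{q+1}$ with $\mathcal M(U_{q+1})=\operatorname{div}R_{q+1}$. They satisfy (3.4) at level $q+1$, and*

$$
\|U_{q+1}-U_q\|_0+\lambda_{q+1}^{-1}\|\partial(U_{q+1}-U_q)\|_0\le K\delta_q^{1/2}.\tag{3.5}
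$$

*If $\operatorname{dist}(t,\mathcal T)>1/\mu_q$, then $U_{q+1}=U_q$ and $R_{q+1}=0$ at time $t$. If $\mathcal T=\mathbb R$, then*

$$
\Big|\mathcal E(U_{q+1})-\mathcal E(U_q)-\tfrac12\int\operatorname{tr}(\vartheta\,\mathrm{Id}-R_q)\Big|\le\delta_{q+1}.\tag{3.6}
$$

*The new pair at time $t$ depends only on the data at times within $1/\mu_q$ of $t$.*

## 4. Charts and Amplitudes

In this section $U$ has type $(\lambda,\mu,\nu)$, and $\Gamma$ is a large number with $\Gamma\mu\le\lambda$. We put $\tilde\mu=\Gamma\mu$ and $\tilde\nu=\Gamma\nu$. In Sections 4.1 and 4.2, classes refer to the rates $(\lambda,\tilde\mu,\tilde\nu)$.

### 4.1. Charts

For $z_0=(t_0,x_0)$ let $Q(k)=\{|t-t_0|<k/\tilde\mu,\ |x-x_0|_\infty<k/\tilde\nu\}$. We lift all fields to $\mathbb R^4$ and write $h_0=h(z_0)$.

**Lemma 4.1.** *There is a map $\Psi:\mathbb R^4\to\mathbb R^3$ with $\nabla\Psi\in\mathcal C(1)$ such that, on $Q(3)$,*

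$$
D_t\Psi=0,\qquad D_B\Psi=h_0,\qquad |\nabla\Psi-\mathrm{Id}|\le K/\Gamma .\tag{4.1}
$$

*Proof.* Let $\Phi^B_s$ and $\Phi^t_s$ be the flows of $D_B$ and $D_t$. Let $\phi\ge0$ be a Gevrey bump supported in $(-1,1)$ with unit integral. With $z=(t,x)$, put

$$
\sigma=\tilde\nu\,\frac{h_0\cdot(x-x_0)}{|h_0|^2},\qquad m=\phi(\sigma)D_B\sigma,\qquad d_s=x\circ\Phi^B_s-x-sh_0=\int_0^s(h\circ\Phi^B_{s'}-h_0)\,ds' .
$$

For a constant $L$ to be chosen, define

$$
\Psi_1=x+\int_{|s|\le L/\tilde\nu}d_s\;m\circ\Phi^B_s\,ds,\qquad
\Psi=\int_{|s|\le5/\tilde\mu}\Psi_1\circ\Phi^t_s\;\tilde\mu\,\phi\big(\tilde\mu(t+s-t_0)\big)\,ds .
$$

*1. Identities.* The points $\Phi^t_sz$ with $z\in Q(3)$ and $|s|\le5/\tilde\mu$ lie in a ball of radius $K/\tilde\nu$ about $z_0$. Fix $L$ large in terms of this $K$ and of $|h_0|^{-1}$, and then take $\Gamma$ large.

Since $\partial h=O(\nu)$, we have $h=h_0+O(1/\Gamma)$ along all the $\Phi^B$-trajectories that start in this ball and occur in the integral. On each of them $\sigma$ is increasing and crosses $[-1,1]$ within $|s|<L/\tilde\nu$. Hence, on the ball,

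$$
\int m\circ\Phi_s^B\,ds=1,\qquad \Psi_1=\int(x\circ\Phi^B_s-sh_0)\,m\circ\Phi^B_s\,ds .
$$

Shifting $s$ in the last integral gives $D_B\Psi_1=h_0$. The same shift in the definition of $\Psi$ gives $D_t\Psi=0$ on $Q(3)$. Since the two flows commute, $D_B\Psi=h_0$ there.

*2. Closeness.* On the ball we have $d_s=O(1/(\Gamma\tilde\nu))$, $\nabla d_s=O(1/\Gamma)$, $m=O(\tilde\nu)$ and $\nabla m=O(\tilde\nu^2)$. The spatial differentials of both flows are $\mathrm{Id}+O(1/\Gamma)$. This gives the last bound in (4.1).

*3. Classes.* For any function $g$, the gradient $u=\nabla(g\circ\Phi^B_s)$ solves $\partial_su=D_Bu+(\nabla h)^Tu$. The analogous equation holds for $\Phi_s^t$. Apply Lemma A.1(iv) to the flows of $D_B/\tilde\nu$ and $D_t/\tilde\mu$. It gives, on all of $\mathbb R^4$,

$$
d_s\in\mathcal C(1/\tilde\nu),\quad \nabla d_s\in\mathcal C(1),\quad m\circ\Phi^B_s\in\mathcal C(\tilde\nu),\quad \nabla(m\circ\Phi^B_s)\in\mathcal C(\tilde\nu^2).
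$$

So $\nabla\Psi_1\in\mathcal C(1)$, and a second application gives $\nabla\Psi\in\mathcal C(1)$. ∎

### 4.2. Partition and coefficients

Take a grid of points $z_J$ with time step $1/\tilde\mu$ and with spatial step in $[\frac1{2\tilde\nu},\frac1{\tilde\nu}]$ dividing $2\pi$. Let $Q_J(k)$ and $\Psi_J$ be the corresponding boxes and charts.

Choose a partition $\sum_J\chi_J^2=1$ in which each $\chi_J$ is a product of rescaled Gevrey bumps in the four variables, supported in $Q_J(1)$. Choose also $0\le\tilde\chi_J\le1$, equal to one on $Q_J(1)$ and supported in $Q_J(2)$. These functions belong to $\mathcal C(1)$ by Lemma A.1(iii).

Let $\zeta^1,\dots,\zeta^6$ be the unit vectors $(e_j\pm e_l)/\sqrt2$ with $j<l$. The tensors $\zeta^i\otimes\zeta^i$ form a basis of the symmetric matrices, and their sum is $2\,\mathrm{Id}$. For an index $I=(J,i)$, choose by a fixed rule a unit vector $k_I$ orthogonal to $h(z_J)$ and to $\zeta^i$. Put

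$$
y_I=k_I\cdot\Psi_J,\qquad y_I'=(\zeta^i\times k_I)\cdot\Psi_J,\qquad \zeta_I=\nabla y_I\times\nabla y_I' .
$$

On $Q_J(3)$ we have $\zeta_I=\zeta^i+O(1/\Gamma)$ and

$$
D_ty_I=D_By_I=D_ty'_I=0,\qquad D_By'_I=\text{const},\qquad \nabla y_I,\nabla y'_I\in\mathcal C(1),\qquad |\nabla y_I|\ge\tfrac12 .\tag{4.2}
$$

Colour the indices $I$ with $M$ colours so that the colour determines $i$, and distinct indices of one colour have disjoint boxes $Q_J(3)$. The boxes have bounded overlap, so $M$ can be an absolute constant.

Now let $R\in\mathcal C(\delta)$ be symmetric, with time support in $\mathcal T$. Let $\vartheta(t)\in\mathcal C(\delta)$ satisfy $\vartheta\ge\delta/K$ and $\vartheta\ge C_*|R|$. If the absolute constant $C_*$ is large enough, then on $Q_J(3)$

$$
\mathrm{Id}-R/\vartheta=\sum_ig_{J,i}\,\zeta_{J,i}\otimes\zeta_{J,i},\qquad g_{J,i}\ge\tfrac14,\qquad g_{J,i}\in\mathcal C(1).
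$$

Keep only those $J$ for which the time support of $\chi_J$ meets $\mathcal T$. For the retained indices, $\chi^2:=\sum\chi_J^2$ depends only on $t$ and equals one on $\mathcal T$. Set

$$
a_I=\chi_J(\vartheta g_I)^{1/2}\in\mathcal C(\delta^{1/2}),\qquad Z=\sum_Ia_I^2\,\zeta_I\otimes\zeta_I=\chi^2(\vartheta\,\mathrm{Id}-R).\tag{4.3}
$$

Then $R+Z=\chi^2\vartheta\,\mathrm{Id}$, so $\operatorname{div}(R+Z)=0$.

### 4.3. Symbols

Fix rates $(\lambda,\mu,\nu)$ and a function $y$ as in (4.2) on a box. Let $\kappa\ge\lambda$ and $\mu\le\omega\le\kappa$.

A *symbol* is a function $g(t,x,\theta)$ that is $2\pi$-periodic in $\theta$ and compactly supported in the box. The class $\hat{\mathcal C}(A)$ is defined by adding $\partial_\theta$ to the frame. We write $\langle g\rangle$ for the mean in $\theta$. When this mean vanishes, $\partial_\theta^{-1}g$ is the primitive with zero mean. The *evaluation* of $g$ is

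$$
g^\sharp(t,x)=g\big(t,x,\kappa y(t,x)+\omega t\big).
$$

It satisfies

$$
\nabla g^\sharp=(\nabla g+\kappa\nabla y\,\partial_\theta g)^\sharp,\qquad D_tg^\sharp=(D_tg+\omega\partial_\theta g)^\sharp,\qquad D_Bg^\sharp=(D_Bg)^\sharp .\tag{4.4}
$$

Since $\partial_ty=-v\cdot\nabla y\in\mathcal C(1)$, Lemma A.1(iii) shows that $g\in\hat{\mathcal C}(A)$ implies $g^\sharp\in\mathcal C(A)$ at the rates $(\kappa,\omega,\nu)$.

If $\langle g\rangle=0$, then

$$
g^\sharp=\operatorname{div}\big(\kappa^{-1}|\nabla y|^{-2}\nabla y\,\partial_\theta^{-1}g\big)^\sharp+g_1^\sharp ,
$$

where $g_1\in\hat{\mathcal C}(A\lambda/\kappa)$ again has zero mean. Iterating gives, for each fixed $N$,

$$
\Big|\int g^\sharp\,dx\Big|\le KA(\lambda/\kappa)^N\times(\text{spatial volume of the box}).\tag{4.5}
$$

## 5. The Complete Deformation

### 5.1. Construction of the compression

**Proposition 5.1.** *Let $U$ have type $(\lambda,\mu,\nu)$, and let $\eta\in\mathcal C(A)$ be a vector field with $\lambda^2A\le\nu$. There is an LDF in $\mathcal C(A)$, vanishing at the times when $\eta$ vanishes, that produces a state $U'$ of the same type with*

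$$
v'-v\in\mathcal C(\mu A),\qquad \rho'-\rho,\ B'-B\in\mathcal C(\lambda A),
$$

$$
\mathcal M(U')-\mathcal M(U)=-\nabla\operatorname{div}\eta+\operatorname{div}\mathcal C(\mu A),\qquad \mathcal E(U')-\mathcal E(U)=O(\mu A).
$$

*Proof.* *1. The LDF.* Let $c^2=p'(\rho)+|B|^2/\rho$, the square of the fast magnetosonic speed across the field. Put $u=\eta/c^2\in\mathcal C(A)$.

Let $\phi$ be a Gevrey bump on $\mathbb R^3$ with unit integral, and write $k_\ell=\ell^{-3}k(\cdot/\ell)$ for any kernel $k$. Since $\partial_\ell\phi_\ell=-\operatorname{div}(x\phi)_\ell$, we have

$$
j:=u-\phi_{1/\mu}*u=\operatorname{div}H,\qquad H^{il}=\int_0^{1/\mu}(x^l\phi)_\ell*u^i\,d\ell .
$$

Lemma A.4(a) gives

$$
j\in\mathcal C(A),\qquad H\in\mathcal C(A/\mu),\qquad \operatorname{div}j=\operatorname{div}u+\mathcal C(\mu A).
$$

Following Moser, set $\rho_s=\rho-s\operatorname{div}j$ and $\xi_s=j/\rho_s\in\mathcal C(A)$. Then $\partial_s\rho_s+\operatorname{div}(\rho_s\xi_s)=0$, so $\rho_s$ is the density of the deformed state $U_s$.

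Lemma A.3 with $\varepsilon=\lambda A$ gives $v_s-v\in\mathcal C(\mu A)$ and $h_s-h\in\mathcal C(\nu A)$. Hence $B_s-B\in\mathcal C(\lambda A)$. Since $\lambda A\le\nu/\lambda$, Lemma A.2 applies to every $U_s$. In the frame of $U$, the operators $D_t$ and $B\cdot\nabla$ of $U_s$ therefore still cost $\mu$ and $\nu$.

We now differentiate the three parts of $\mathcal M(U_s)$ in $s$, dropping the index $s$.

*2. Inertia.* Let $G=\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)=\rho D_tv\in\mathcal C(\mu)$. By (B.2),

$$
\partial_sG=\rho D_t^2\xi-\operatorname{div}(G\otimes\xi),\qquad G\otimes\xi\in\mathcal C(\mu A).
$$

Define $Tg=\partial_tg+\operatorname{div}(g\otimes v)$ on vector fields. Then $T(\rho g)=\rho D_tg$. Moreover,

$$
T\operatorname{div}H=\operatorname{div}\hat TH,\qquad (\hat TH)^{il}=D_tH^{il}+H^{il}\operatorname{div}v-H^{ik}\partial_kv^l .
$$

Therefore $\rho D_t^2\xi=T^2j=\operatorname{div}\hat T^2H$, and $\hat T^2H\in\mathcal C(\mu A)$.

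*3. Magnetic tension.* By (B.1), $\partial_sB=\operatorname{curl}(\xi\times B)$ with $\xi\times B\in\mathcal C(A)$. Formula (B.3), without the time derivative, gives $\partial_s\operatorname{div}(B\otimes B)=\operatorname{div}\mathcal C(\nu A)$.

*4. Pressure.* We have $\partial_sB=B\cdot\nabla\xi-\xi\cdot\nabla B-B\operatorname{div}\xi$ and $\operatorname{div}\xi=\rho^{-1}\operatorname{div}j+\mathcal C(\nu A)$. Hence

$$
\partial_sP=p'(\rho)\partial_s\rho+B\cdot\partial_sB=-c_s^2\operatorname{div}j+\mathcal C(\nu A).
$$

Here $c_s^2-c^2$ and $\operatorname{div}j$ both lie in $\mathcal C(\lambda A)$, and $\lambda^2A^2\le\nu A$. Also $c^2\operatorname{div}u=\operatorname{div}\eta+\mathcal C(\nu A)$. Thus $\partial_sP=-\operatorname{div}\eta+\mathcal C(\mu A)$. Integrating Steps 2–4 in $s$ proves the momentum identity.

*5. Energy.* Integration by parts gives

$$
\partial_s\mathcal E=\int\rho v\cdot\partial_sv+j\cdot\nabla\big(\tfrac12|v|^2+\Pi'(\rho)\big)+(\xi\times B)\cdot\operatorname{curl}B .
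$$

Each term is $O(\mu A)$. ∎

### 5.2. Construction of the corrector

In this subsection we are in the setting of Proposition 3.1, and we drop the index $q$. Apply Section 4 with $\Gamma=\Gamma_q$, and put

$$
(\lambda_1,\mu_1,\nu_1)=(\Gamma^M\lambda,\ \Gamma^{M+1}\mu,\ \Gamma\nu),\qquad \mathfrak e=\Gamma^{4M+2}r^{-2/3}\delta=\Gamma^{-2}\delta_{q+1}.
$$

Until the end of Section 6, the subscript $1$ on a rate refers to this definition. Since $\Gamma$ is a fixed negative power of $\delta$, (3.2) lets us fix $N$, independent of $q$ and $\Lambda$, with $\lambda_1\Gamma^{-N}\le1/r$.

**Proposition 5.2.** *There is a deformation $U^*$ of $U$, of type $(\lambda_1,\mu_1,\nu_1)$, with $U^*-U\in\mathcal C(\delta^{1/2})$. There are functions $y_I^*,y_I'^*$ that satisfy (4.2) for $U^*$ on $Q_J(2)$. There are amplitudes $a_I^*\in\mathcal C(\delta^{1/2})$ with pairwise disjoint supports in $Q_J(1)$. With $\zeta_I^*=\nabla y_I^*\times\nabla y_I'^*$ and $Z^*=\sum(a_I^*)^2\zeta_I^*\otimes\zeta_I^*$, they satisfy*

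$$
\mathcal M(U^*)-\mathcal M(U)+\operatorname{div}Z^*=\operatorname{div}Z+\operatorname{div}\mathcal C(\mathfrak e)+\mathcal C(\mathfrak e),\tag{5.1}
$$

$$
\mathcal E(U^*)-\mathcal E(U)+\tfrac12\int\operatorname{tr}Z^*=\tfrac12\int\operatorname{tr}Z+O(\mathfrak e).\tag{5.2}
$$

*Proof.* *1. Separating the supports.* Fix periodic Gevrey functions $\alpha$ and $\tilde\alpha$ with the following properties: $\langle\alpha^2\rangle=1$; $0\le\tilde\alpha\le1$; $\tilde\alpha=1$ near $\operatorname{supp}\alpha$; and $\tilde\alpha=0$ on half of the period.

For $0\le c\le M$ put $\kappa_c=\Gamma^c\lambda$ and $\omega_c=\Gamma^{c+1}\mu$. We say *level $c$* for the rates $(\kappa_c,\omega_c,\Gamma\nu)$. If $I$ has colour $c\ge1$, we measure its symbols at level $c-1$ and evaluate them at $\theta=\kappa_cy_I+\omega_ct$. The evaluations then satisfy the same bounds at level $c$. Define

$$
w_I=\frac{1-\tilde\chi_J\tilde\alpha(\theta)}{\langle(1-\tilde\chi_J\tilde\alpha)^2\rangle^{1/2}} .
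$$

Then $\langle w_I^2\rangle=1$, and $w_I=1$ outside $\operatorname{supp}\tilde\chi_J$.

Starting from $a_I^0=a_I$, we define $a^c$ from $a^{c-1}$. On the box of each index $I$ of colour $c$, set

$$
a_I^c=\alpha^\sharp a_I^{c-1},\qquad a_{I'}^c=w_I^\sharp\,a_{I'}^{c-1}\quad(I'\ne I).
$$

Outside these boxes nothing changes. The function $w_I^\sharp$ vanishes near $\operatorname{supp}a_I^c$, and later steps only shrink supports. So the amplitudes $a_I^*:=a_I^M$ have pairwise disjoint supports. By induction, $a_I^c\in\mathcal C(\delta^{1/2})$ at level $c$.

Put $Z_c=\sum(a_I^c)^2\zeta_I\otimes\zeta_I$. Then $Z_c-Z_{c-1}$ is the sum, over the indices $I$ of colour $c$, of the evaluations of

$$
F_I=(\alpha^2-1)(a_I^{c-1})^2\zeta_I\otimes\zeta_I+(w_I^2-1)\sum_{I'\ne I}(a_{I'}^{c-1})^2\zeta_{I'}\otimes\zeta_{I'} .
$$

Each $F_I$ lies in $\hat{\mathcal C}(\delta)$ and has zero mean. Summing over the colours gives $Z_M-Z=\sum_IF_I^\sharp$.

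*2. The linearized equation.* With the notation of Appendix B, define the operator on one-forms

$$
\mathscr G\Theta=\operatorname{curl}\mathcal D_t^2\Theta+2(\operatorname{curl}\mathcal D_t\Theta)\cdot\nabla v .
$$

Fix $I$ of colour $c$. Write $\kappa=\kappa_c$, $\omega=\omega_c$ and $k=\kappa\nabla y_I$. For a vector symbol $f\in\hat{\mathcal C}(A)$ with zero mean, put

$$
\Theta=-\frac{k\times\partial_\theta^{-3}f}{\omega^2|k|^2}\in\hat{\mathcal C}\Big(\frac A{\kappa\omega^2}\Big),\qquad
\eta=\frac{(k\cdot\partial_\theta^{-2}f)\,k}{|k|^4}\in\hat{\mathcal C}\Big(\frac A{\kappa^2}\Big).
$$

Expand $\mathscr G\Theta^\sharp+\nabla\operatorname{div}\eta^\sharp$ by (4.4). The terms in which all derivatives fall on $\theta$ are

$$
\omega^2k\times\partial_\theta^3\Theta+k\,(k\cdot\partial_\theta^2\eta)=f .
$$

In every other term, a factor $\kappa$ or $\omega$ is replaced by a derivative at level $c-1$ or by $\nabla v$. This gains $\Gamma^{-1}$. All coefficients are independent of $\theta$, so the remainder is a symbol in $\hat{\mathcal C}(A/\Gamma)$ with zero mean.

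Apply this $N$ times, starting from the symbol of $-\operatorname{div}F_I^\sharp$, which lies in $\hat{\mathcal C}(\kappa\delta)$. Add the resulting potentials, and sum over $I$. At level $M$, that is, at the rates $(\lambda_1,\mu_1,\nu_1)$, we obtain

$$
\mathscr G\Theta+\nabla\operatorname{div}\eta=-\operatorname{div}(Z_M-Z)+\mathcal C(\delta/r),\qquad \Theta\in\mathcal C(\delta/\mu^2),\quad \eta\in\mathcal C(\delta/\lambda).\tag{5.3}
$$

*3. The nonlinear terms.* Deform $U$ by the LDF $\xi=\rho^{-1}\operatorname{curl}\Theta$. It lies in $\mathcal C(\varepsilon_1/\lambda_1)$, where

$$
\varepsilon_1=\lambda_1^2\delta/\mu^2=\Gamma^{2M}r^{-2/3}\le1 .
$$

By Lemmas B.1 and A.3, the potentials of the increments satisfy

$$
A_w=\mathcal D_t\Theta+\mathcal C(\varepsilon_1\mu_1\delta/\mu^2),\qquad A_b\in\mathcal C(\nu_1\delta/\mu^2).
$$

Consequently $w\in\mathcal C(\varepsilon_1\mu_1/\lambda_1)\subset\mathcal C(\delta^{1/2})$ and $b\in\mathcal C(\varepsilon_1\nu_1/\lambda_1)$. By Lemma A.2 the new state $U'$ has type $(\lambda_1,\mu_1,\nu_1)$.

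Insert these bounds in (B.5). The term $\mathcal D_t\Theta$ contributes $\mathscr G\Theta$. The rest of $A_w$ and the tensor $\rho w\otimes w$ contribute stresses of amplitude $\varepsilon_1\delta\mu_1^2/\mu^2=\mathfrak e$. Apart from $\nabla\operatorname{div}(A_b\times B)$, the magnetic terms contribute stresses of amplitude $\delta\nu_1^2/\mu^2\le\mathfrak e$. With (5.3) we get

$$
\mathcal M(U')-\mathcal M(U)=-\operatorname{div}(Z_M-Z)+\nabla\operatorname{div}(A_b\times B-\eta)+\operatorname{div}\mathcal C(\mathfrak e)+\mathcal C(\mathfrak e).
$$

By (3.2), $\mu^2\le\lambda\nu$. So $A_b\times B-\eta\in\mathcal C(A)$ with $A=\nu_1\delta/\mu^2$. This amplitude satisfies

$$
\lambda_1^2A=\varepsilon_1\nu_1\le\nu_1,\qquad \mu_1A=\Gamma^{M+2}\delta/r\le\mathfrak e .
$$

Proposition 5.1 therefore removes the gradient term with an error $\operatorname{div}\mathcal C(\mathfrak e)$. Let $U^*$ be the resulting state.

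*4. Transport of the charts.* Let $Y$ be the composition of the two deformations. Put $y_I^*=y_I\circ Y^{-1}$ and $y_I'^*=y_I'\circ Y^{-1}$. The map $Y$ intertwines the operators $D_t,D_B$ of $U$ with those of $U^*$. So the identities in (4.2) hold on $Y(Q_J(3))$. This set contains $Q_J(2)$, because $Y$ fixes time and moves points by $O(\varepsilon_1/\lambda_1)$.

Both LDFs lie in $\mathcal C(\varepsilon_1/\lambda_1)$. By Lemma A.3, the gradients of $y_I$ and $y_I'$ change by $\mathcal C(\varepsilon_1)$. Hence $Z^*-Z_M\in\mathcal C(\varepsilon_1\delta)\subset\mathcal C(\mathfrak e)$, which proves (5.1). Lemma A.2 carries all these estimates over to the frame of $U^*$.

*5. Energy.* Both $\operatorname{tr}(Z_M-Z)$ and $\mathcal D_t\Theta\cdot\operatorname{curl}v$ are sums of evaluations of symbols in $\hat{\mathcal C}(\delta)$ with zero mean. By (4.5), their integrals are $O(\delta\Gamma^{-N})$. The other terms in (B.6) are $O(\mathfrak e)$ by Step 3, and so is the energy of the compression. This proves (5.2). ∎

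### 5.3. Construction of the principal perturbation

The next statement is general. It will also be used for the initial step.

**Proposition 5.3.** *Let $U$ have type $(\lambda,\mu,\nu)$, and let $0<\delta\le1$. Let $y_I,y'_I$ satisfy (4.2) on a family of boxes with bounded overlap. Let $a_I\in\mathcal C(\delta^{1/2})$ have pairwise disjoint compact supports in these boxes, and put $Z=\sum a_I^2\zeta_I\otimes\zeta_I$. Fix an integer $N\ge1$, and suppose that*

$$
\omega\ge\mu,\qquad \varepsilon:=\lambda\delta^{1/2}/\omega\le1,\qquad \mu':=\lambda'\delta^{1/2}\ge\omega .
$$

*Put $\nu'=\mu'\nu/\omega$ and*

$$
\mathfrak e'=\delta\big(\varepsilon^2+(\mu/\omega)^N+\nu/\omega+\omega/\mu'\big).
$$

*Then there is a deformation $U'$ of $U$, of type $(\lambda',\mu',\nu')$, with*

$$
\mathcal M(U')-\mathcal M(U)=\operatorname{div}\big(Z+\mathcal C(\mathfrak e')\big),\qquad \mathcal E(U')-\mathcal E(U)=\tfrac12\int\operatorname{tr}Z+O(\mathfrak e').
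$$

*The increments satisfy*

$$
v'-v\in\mathcal C(\delta^{1/2}),\qquad \rho'-\rho,\ B'-B\in\mathcal C(\delta^{1/2}\nu/\omega),
$$

$$
\rho'v'-\rho v=\operatorname{curl}\mathcal C(\delta^{1/2}/\lambda')+\mathcal C(\delta^{1/2}\nu/\omega).
$$

*The deformation is trivial outside the time support of the amplitudes. Every class of $U$ is contained in the corresponding class of $U'$.*

*Proof.* Note that $\lambda/\lambda'=\varepsilon\omega/\mu'\le\omega/\mu'$. The LDF will be a sum of fields supported in the disjoint sets $\operatorname{supp}a_I$. Each of these sets is invariant under its flow. We may therefore work with one index and omit it. Symbols are evaluated at $\theta=\lambda'y+\omega t$.

*1. The potential.* Put $\hat a=(2\rho)^{1/2}a$ and

$$
f=\frac1{\lambda'}\sum_{n=0}^{N-1}(-1)^n\omega^{-n-1}D_t^n\hat a\;\partial_\theta^{-n-1}\sin\theta\ \in\ \hat{\mathcal C}\Big(\frac{\delta^{1/2}}{\omega\lambda'}\Big).
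$$

The sum telescopes under $D_t+\omega\partial_\theta$:

$$
g_0:=(D_t+\omega\partial_\theta)f=\frac1{\lambda'}\Big(\hat a\sin\theta+\hat{\mathcal C}\big(\delta^{1/2}(\mu/\omega)^N\big)\Big).\tag{5.4}
$$

Take $\Theta=f^\sharp dy'$ and

$$
\xi=\rho^{-1}\operatorname{curl}\Theta=\rho^{-1}\big(\lambda'\partial_\theta f\,\zeta+\nabla f\times\nabla y'\big)^\sharp .
$$

The symbol of $\xi$ lies in $\hat{\mathcal C}(\varepsilon/\lambda)$. Since $\zeta\cdot\nabla y=0$, the symbol of $\lambda'\xi\cdot\nabla y$ lies in $\hat{\mathcal C}(\varepsilon)$. So the vector field

$$
\hat\xi=\xi\cdot\nabla+\lambda'(\xi\cdot\nabla y)\,\partial_\theta ,
$$

with symbols as coefficients, is a combination of the extended frame with coefficients in $\hat{\mathcal C}(\varepsilon)$. It satisfies $(\hat\xi g)^\sharp=\xi\cdot\nabla g^\sharp$.

*2. The increments.* By (4.2), $\mathcal D_t\Theta=g_0^\sharp\,dy'$ and $\mathcal L_h\Theta=(D_Bf)^\sharp dy'$. The flow preserves $y'$, because $\xi\cdot\nabla y'=0$. Lemma B.1 therefore gives

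$$
A_w=\varphi^\sharp dy',\qquad \varphi=\int_0^1g_s\,ds,\qquad \partial_sg_s+\hat\xi g_s=0 .
$$

In the same way $A_b=\psi^\sharp dy'$, with $D_Bf$ in place of $g_0$. Lemma A.1(iv), applied in the extended frame, and Taylor's formula in $s$ give

$$
\varphi\in\hat{\mathcal C}\Big(\frac{\delta^{1/2}}{\lambda'}\Big),\qquad \psi\in\hat{\mathcal C}\Big(\frac{\nu\delta^{1/2}}{\omega\lambda'}\Big),\qquad \varphi=g_0-\tfrac12\hat\xi g_0+\hat{\mathcal C}\Big(\frac{\varepsilon^2\delta^{1/2}}{\lambda'}\Big).\tag{5.5}
$$

At the rates $(\lambda',\omega,\nu)$ it follows that $w\in\mathcal C(\delta^{1/2})=\mathcal C(\mu'/\lambda')$ and $b\in\mathcal C(\delta^{1/2}\nu/\omega)=\mathcal C(\nu'/\lambda')$. Since $\mu'\ge\omega$ and $\nu'\ge\nu$, Lemma A.2 shows that the deformed state has type $(\lambda',\mu',\nu')$.

*3. Linear and magnetic terms.* We estimate the terms of (B.5) at the rates $(\lambda',\omega,\nu)$. The terms

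$$
\mathcal D_tA_w,\qquad \mathcal L_BA_b,\qquad A_w\times\nabla v,\qquad A_b\times\nabla B,\qquad A_b\cdot\operatorname{curl}B
$$

lie in $\mathcal C(\delta^{1/2}\omega/\lambda')=\mathcal C(\delta\omega/\mu')$. The terms quadratic in $b$ lie in $\mathcal C(\delta\nu^2/\omega^2)$.

*4. The quadratic term.* We have $\rho w=(\lambda'\partial_\theta\varphi\,\zeta+\nabla\varphi\times\nabla y')^\sharp$. Hence

$$
\rho w\otimes w=\rho^{-1}G^\sharp\,\zeta\otimes\zeta+\mathcal C(\delta\lambda/\lambda'),\qquad G=(\lambda'\partial_\theta\varphi)^2\in\hat{\mathcal C}(\delta).
$$

Under $\theta\mapsto\theta+\pi$, the symbol $g_0$ and the coefficients of $\hat\xi$ change sign, while $\hat\xi g_0$ does not. So the product of $\partial_\theta g_0$ and $\partial_\theta\hat\xi g_0$ has zero mean. By (5.4) and (5.5),

$$
\langle G\rangle=\rho a^2+\mathcal C\big(\delta\varepsilon^2+\delta(\mu/\omega)^N\big).
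$$

For the oscillating part put $V=\rho^{-1}(G-\langle G\rangle)\zeta$. We have $\operatorname{div}\zeta=0$ and $\zeta\cdot\nabla y=0$. The $i$th component of $\operatorname{div}(V^\sharp\otimes\zeta)$ is therefore

$$
(\zeta\cdot\nabla V^i)^\sharp=-\frac1{\lambda'}\operatorname{div}\big(\nabla\partial_\theta^{-1}V^i\times\nabla y'\big)^\sharp .
$$

This is the divergence of a field in $\mathcal C(\delta\lambda/\lambda')$. Altogether,

$$
\operatorname{div}(\rho w\otimes w)=\operatorname{div}\big(a^2\zeta\otimes\zeta+\mathcal C(\mathfrak e')\big).
$$

The same expansion, with (4.5) and (B.6), gives the energy identity.

*5. Compression.* The only remaining term of (B.5) is $\nabla\operatorname{div}(A_b\times B)$, where $A_b\times B\in\mathcal C(A)$ with $A=\nu'/\lambda'^2$. Apply Proposition 5.1 at the rates $(\lambda',\mu',\nu')$. It removes this term with stress and energy errors of amplitude $\mu'A=\delta\nu/\omega$. It changes the state by $\mathcal C(\lambda'A)=\mathcal C(\delta^{1/2}\nu/\omega)$. ∎

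## 6. Closing the Iteration

*Proof of Proposition 3.1.* Apply Proposition 5.2. Then apply Proposition 5.3 to $U^*$ and $a_I^*$ at the rates $(\lambda_1,\mu_1,\nu_1)$, with

$$
\omega=\Gamma\mu_1,\qquad \lambda'=\lambda_{q+1}/\Gamma .
$$

Call the resulting state $U_{q+1}$. The parameters satisfy

$$
\varepsilon=\Gamma^{-2}r^{-1/3},\qquad \frac\omega{\mu'}=\Gamma^{M+3}r^{-2/3}\le1,\qquad \frac{\nu_1}\omega\le\frac1r,\qquad \Big(\frac{\mu_1}\omega\Big)^N\le\frac1r .
$$

So the hypotheses of Proposition 5.3 hold, and $\mathfrak e'\le4\mathfrak e$.

**Stress.** Since $\operatorname{div}(R_q+Z)=0$, formula (5.1) gives

$$
\mathcal M(U_{q+1})=\operatorname{div}\mathcal C(\mathfrak e)+\mathcal C(\mathfrak e)
$$

in the frame of $U_{q+1}$ at the rates $(\lambda',\mu',\nu')$. This field has zero mean, because each deformation changes $\mathcal M$ by a divergence. Lemma A.4(b) provides a symmetric

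$$
R_{q+1}\in\mathcal C(\Gamma^{-2}\delta_{q+1}\log\lambda')
$$

with $\operatorname{div}R_{q+1}=\mathcal M(U_{q+1})$.

**Constants.** We have $\Gamma\lambda'=\lambda_{q+1}$. By (3.2) and $\iota\le\frac13-\beta$,

$$
\mu_{q+1}\ge\lambda_{q+1}\delta^{1/2}r^{1/3-\beta}\ge\Gamma\mu',\qquad
\nu_{q+1}=\frac{\mu_{q+1}}{r^{1+\iota}}\ge\frac{\lambda_{q+1}\delta^{1/2}}r\ge\Gamma\nu' .
$$

Passing to the rates of level $q+1$ therefore multiplies $|\cdot|_n$ by at most $\Gamma^{-n}$. For large $\Lambda$ we have $\Gamma\ge4K^2\log\lambda'$, uniformly in $q$. This absorbs all constants and gives (3.4) at level $q+1$.

**Increments, energy and support.** All increments lie in $\mathcal C(\delta^{1/2})$ with spatial rate at most $\lambda'$, which gives (3.5). Formula (5.2) and Proposition 5.3 give (3.6), because $K\mathfrak e\le\delta_{q+1}$ and $\chi=1$ when $\mathcal T=\mathbb R$.

The retained boxes lie within $4/(\Gamma\mu)$ of $\mathcal T$ in time. The charts use the data only on time intervals of length $O(1/(\Gamma\mu))$. All other operations are differential or act at fixed time. This proves the assertions on support and dependence. ∎

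## 7. Initialization and Passage to the Limit

### 7.1. The initial iterate

Let $\bar U$ be as in Theorem 1.2. The field $\mathcal M(\bar U)$ has zero mean. So $\bar R=\mathcal R\mathcal M(\bar U)$, with $\mathcal R$ as in Lemma A.4, is symmetric and Gevrey, and $\operatorname{div}\bar R=\mathcal M(\bar U)$. This stress need not be small.

**Lemma 7.1.** *Let $\mathcal T$ be a closed set containing the time support of $\bar R$. Let $\vartheta(t)$ be Gevrey, with $\inf\vartheta>0$ and $\vartheta\ge C_*|\bar R|$. For large $\Lambda$ there is a deformation $U_0$ of $\bar U$, with a stress $R_0$, that satisfies (3.3) and (3.4) with $K_0$ independent of $\Lambda$. Moreover,*

$$
\|\rho_0-\bar\rho\|_0+\|B_0-\bar B\|_0+\|\rho_0v_0-\bar\rho\bar v\|_{H^{-1}}\le K\Lambda^{-2}.
$$

*The assertions of Proposition 3.1 on support and dependence hold with $1/\Lambda$ in place of $1/\mu_q$. If $\mathcal T=\mathbb R$, then*

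$$
\Big|\mathcal E(U_0)-\mathcal E(\bar U)-\tfrac12\int\operatorname{tr}(\vartheta\,\mathrm{Id}-\bar R)\Big|\le\delta_0 .
$$

*Proof.* Here $K$ may depend on the bounds for $\bar U$ and $\vartheta$. Put $\Gamma=\Lambda^2$. The state $\bar U$ has type $(\Gamma,1,1)$. Section 4.2, with $\delta=1$, gives $a_I,\zeta_I\in\mathcal C(1)$ at the rates $(\Gamma,\Gamma,\Gamma)$. Since $|\zeta_I-\zeta^i|\le K/\Gamma$, we have $\zeta_I-\zeta^i\in\mathcal C(1/\Gamma)$ at the rates $(\Gamma^3,\Gamma^3,\Gamma^3)$.

We separate the supports with Mikado profiles [8]. For each colour $c$ choose a closed geodesic of $\mathbb T^3$ in the direction $\zeta^i$ of that colour. Generic translates of these $M$ geodesics are pairwise disjoint. Let $\alpha_c$ be Gevrey functions supported in disjoint tubes around them, with $\zeta^i\cdot\nabla\alpha_c=0$ and with mean square one. Write $\alpha_c^2-1=\operatorname{div}\phi_c$ with $\phi_c$ periodic and Gevrey.

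The amplitudes $a_I^*=a_I\,\alpha_c(\Gamma^3x)$, where $c$ is the colour of $I$, have disjoint supports. The tensor $Z^*=\sum(a_I^*)^2\zeta_I\otimes\zeta_I$ satisfies

$$
Z^*-Z=\sum_I(\alpha_c^2-1)(\Gamma^3x)\,a_I^2\,\zeta^i\otimes\zeta^i+\mathcal C(1/\Gamma).
$$

The divergence of the $I$th term is $(\operatorname{div}\phi_c)(\Gamma^3x)\,u_I$, where $u_I=(\zeta^i\cdot\nabla a_I^2)\zeta^i$. This equals

$$
\Gamma^{-3}\operatorname{div}\big(u_I\otimes\phi_c(\Gamma^3x)\big)-\Gamma^{-3}\phi_c(\Gamma^3x)\cdot\nabla u_I .
$$

Since $u_I\in\mathcal C(\Gamma)$ and $\nabla u_I\in\mathcal C(\Gamma^2)$, we obtain

$$
\operatorname{div}(Z^*-Z)=\operatorname{div}\mathcal C(1/\Gamma)+\mathcal C(1/\Gamma).
$$

One integration by parts also gives $\int\operatorname{tr}(Z^*-Z)=O(1/\Gamma)$.

Now apply Proposition 5.3 with $\delta=1$, $N=1$, $\lambda=\mu=\nu=\Gamma^3$, $\omega=\Gamma^4$ and $\lambda'=\Gamma^5$. Then $\mathfrak e'\le4/\Gamma$. With Lemma A.4(b), we obtain a state $U_0$ of type $(\Lambda^{10},\Lambda^{10},\Lambda^8)$ and a stress $R_0\in\mathcal C(\Lambda^{-2}\log\Lambda)$.

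Since $\nu_0\ge\Lambda^{11}$ and $\delta_0=\Lambda^{-1}$, this implies (3.4) for large $\Lambda$. The other assertions follow from Proposition 5.3 as in Section 6. ∎

### 7.2. Convergence and conserved quantities

*Proof of Theorem 1.2.* Start from Lemma 7.1, double its constant $K_0$, and iterate Proposition 3.1. By (3.5), the total change of the state is at most $K\sum_q\delta_q^{1/2}$. This tends to zero as $\Lambda\to\infty$, so (3.3) persists. It remains to specify $\mathcal T$ and $\vartheta$ at each step.

*Case (b).* In the first step take the given $\mathcal T$ and a large constant $\vartheta$. At step $q$ take $\vartheta=C_*\delta_q$, and let $\mathcal T$ be the time support of $R_q$. All changes occur within $\Lambda^{-1}+\sum_q\mu_q^{-1}<\epsilon$ of the original set.

*Case (a).* Take $\mathcal T=\mathbb R$ throughout. Put $C_1=2(2\pi)^3(C_*+1)+2$ and $e_*=C_1\sup|\bar R|$. We maintain the bound

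$$
|e-\mathcal E(U_q)-C_1\delta_q|\le\delta_q .\tag{7.1}
$$

In the first step define $\vartheta$ by

$$
\tfrac12\int\operatorname{tr}(\vartheta\,\mathrm{Id}-\bar R)=e-\mathcal E(\bar U)-C_1\delta_0 .
$$

The hypotheses of Lemma 7.1 hold uniformly for large $\Lambda$, and the lemma gives (7.1) for $q=0$. At step $q$ define $\vartheta$ by

$$
\tfrac12\int\operatorname{tr}(\vartheta\,\mathrm{Id}-R_q)=e-\mathcal E(U_q)-C_1\delta_{q+1}.
$$

By (7.1) and $|R_q|\le\delta_q$, we have $C_*\delta_q\le\vartheta\le K\delta_q$.

To bound the derivatives of $\vartheta$, we use the two identities

$$
\frac d{dt}\mathcal E(U_q)=\int v_q\cdot\mathcal M(U_q)=-\int R_q:\nabla v_q,\qquad
\frac d{dt}\int f=\int(D_tf+f\operatorname{div}v_q).
$$

By Lemma A.1(ii), the second identity shows that the $n$th derivative of $\int f$ is at most $AK^{n+1}n!^2\mu_q^n$ when $f\in\mathcal C(A)$. Apply this to $\operatorname{tr}R_q\in\mathcal C(\delta_q)$ and to $R_q:\nabla v_q\in\mathcal C(\delta_q\mu_q)$. The derivatives of $e$ are also admissible, because $\delta_q\mu_q\ge1$. So $\vartheta$ satisfies the hypothesis of Proposition 3.1 with $K_1$ independent of $q$ and $\Lambda$. Then (3.6) gives (7.1) at level $q+1$.

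*The limit.* Interpolating (3.5) gives

$$
\|U_{q+1}-U_q\|_{C^\gamma}\le K\delta_q^{1/2}\lambda_{q+1}^\gamma=K\Lambda^{11\gamma}\,\delta_q^{\frac12\left(1-\gamma(1+\iota)/\beta\right)} .
$$

The exponent of $\delta_q$ is positive, so $U_q$ converges in $C^\gamma(\mathbb R\times\mathbb T^3)$. Since $R_q\to0$ uniformly, the limit $U$ is a weak solution. In case (a) its energy is $e$, by (7.1).

The first three terms of (1.1) tend to zero as $\Lambda\to\infty$, by Lemma 7.1 and (3.5). The fourth does too, because $\mathcal H^\times=\int\rho v\cdot h$ and $\rho v$ is bounded independently of $\Lambda$.

Along any deformation, $\partial_sB=\operatorname{curl}(\xi\times B)$. This preserves the mean of $B$. When the mean is zero, it also gives $\partial_s\mathcal H^{\rm mag}=2\int B\cdot(\xi\times B)=0$. Both quantities pass to the uniform limit. ∎

*Proof of Theorem 1.1.* Take

$$
\bar\rho=1,\qquad \bar B=(\cos x_3,\sin x_3,0),\qquad \bar v=(\sin t)\,\bar B .
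$$

This is a Gevrey state with zero total momentum. Since $\operatorname{curl}\bar B=-\bar B$, its magnetic helicity is $-8\pi^3$. Its cross-helicity is $8\pi^3\sin t$. Apply Theorem 1.2(a) with $\epsilon=\frac12$ and $e(t)=C-\tanh t$, where $C$ is large. ∎

*Proof of Corollary 1.3.* (i) The Cauchy–Kovalevskaya theorem gives an analytic solution $U$ for $|t|\le T$, with $\rho>0$ and $B\ne0$. Let $u_0=\int\rho v/\int\rho$. Let $\tau:\mathbb R\to[-T,T]$ be Gevrey, with $\tau(t)=t$ near zero and $\tau$ constant for large $|t|$. Define

$$
(\bar\rho,\bar v,\bar B)(t,x)=\big(\rho,\ \tau'v+(1-\tau')u_0,\ B\big)\big(\tau,\ x-(t-\tau)u_0\big).
$$

This is a Gevrey state with constant total momentum, and it equals $U$ near $t=0$. Apply Theorem 1.2(b).

(ii) In the proof of Theorem 1.1 use the profiles $e_s=C-\tanh t-s\phi(t)$, $0\le s\le1$. Here $\phi$ is Gevrey, nondecreasing, nonconstant and zero for $t\le1$. One value of $\Lambda$ works for all $s$. By the assertions on dependence in Proposition 3.1 and Lemma 7.1, the resulting solutions agree for $t\le0$. Their energies are strictly decreasing and pairwise distinct. ∎

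## Appendix A. Properties of the Derivative Classes

The definition of $\mathcal C(A)$ makes sense for any finite frame $X_1,\dots,X_d$ of vector fields. Parts (i)–(iii) of the next lemma are local.

**Lemma A.1 (Class calculus).**

*(i) $\mathcal C(A)\,\mathcal C(A')\subset\mathcal C(AA')$ and $X_k\,\mathcal C(A)\subset\mathcal C(A)$.*

*(ii) Let $Y_j=\sum_kc_{jk}X_k+c_j$ be finitely many operators with coefficients in $\mathcal C(1)$. The $c_j$ may be matrices. If $f\in\mathcal C(A)$, then $|Y_{j_n}\cdots Y_{j_1}f|\le AK^{n+1}n!^2$.*

*(iii) Let $g(z,\theta)\in\mathcal C(A)$ for the frame enlarged by the derivatives in $\theta$. If $X_k\sigma\in\mathcal C(1)$ for all $k$, then $g(z,\sigma(z))\in\mathcal C(A)$. In particular, Gevrey functions of elements of $\mathcal C(1)$ lie in $\mathcal C(1)$.*

*(iv) Suppose that the commutators $[X_j,X_k]$ and a complete vector field $\xi_s$ are combinations of the frame with coefficients in $\mathcal C(1)$. Let*

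$$
\partial_su+\xi_su=Lu+g\qquad(|s|\le K),
$$

*with $L\in\mathcal C(1)$ and $u|_{s=0},g\in\mathcal C(A)$. Then $u_s\in\mathcal C(A)$.*

*Proof.* (i) Use the Leibniz rule, together with $\sum_i\binom ni\,i!^2(n-i)!^2\le(n+1)n!^2$ and $(n+1)!^2\le4^nn!^2$.

(ii) Expand by the Leibniz rule. Each term is a product of $f$ and $n$ coefficients, carrying $n_0,\dots,n_n$ frame derivatives with $\sum n_i\le n$. Give such a term the weight $\prod n_i!$, which is at most $n!$. The term is then bounded by $AK^{2n+1}n!$ times its weight.

The $(i+1)$st operator differentiates one of the $i+1$ existing factors, or none of them. So it multiplies the total weight by at most $d(2i+1)+1\le2d(i+1)$. The final total weight is therefore at most $(2d)^nn!$.

(iii) We have $X_k[g(z,\sigma)]=\big((X_k+X_k\sigma\cdot\partial_\theta)g\big)(z,\sigma)$. Apply (ii).

(iv) Write $[X_j,\xi_s]=\sum_kc_{jk}X_k$ with $c_{jk}\in\mathcal C(1)$. Let $W$ be a composition of $n$ frame fields. Commuting $\xi_s$ through $W$ gives

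$$
|[W,\xi_s]u|\le d\sum_{i=0}^{n-1}\binom n{i+1}|c|_i\,|u|_{n-i}.
$$

Put $u_n=|u|_n/n!^2$, and note that $\binom n{i+1}i!^2(n-i)!^2\le n\cdot n!^2$. Integrating the equation for $Wu$ along the flow gives, for $s\ge0$,

$$
u_n(s)\le AK^{n+1}+K(n+1)\int_0^s\sum_{i=0}^nK^iu_{n-i}\,ds' .
$$

By induction on $n$ and Gronwall's inequality, $u_n(s)\le2AK(2K)^ne^{4K(n+1)s}$. Negative $s$ is treated in the same way. ∎

The frame of a state of type $(\lambda,\mu,\nu)$ satisfies the commutator hypothesis of (iv). Indeed,

$$
[\partial,D_t]=\partial v\cdot\nabla,\qquad [\partial,D_B]=\partial h\cdot\nabla,\qquad [D_t,D_B]=0 .
$$

**Lemma A.2 (Change of state).** *Let $U$ have type $(\lambda,\mu,\nu)$. Let $U'$ be a state with $\rho',|B'|\ge K^{-1}$ and*

$$
v'-v\in\mathcal C(\mu/\lambda),\qquad \rho'-\rho,\ B'-B\in\mathcal C(\nu/\lambda).
$$

*Then every class of $U$ is contained in the corresponding class of $U'$, and $U'$ has type $(\lambda,\mu,\nu)$.*

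*Proof.* We have $\mu^{-1}D_t'=\mu^{-1}D_t+\frac\lambda\mu(v'-v)\cdot\lambda^{-1}\nabla$, and similarly for $D_B'$. Lemma A.1(ii) gives the inclusion of classes. The bounds (3.1) for $U'$ hold in the old frame, and hence in the new one. ∎

**Lemma A.3 (Small deformations).** *Let $U$ have type $(\lambda,\mu,\nu)$, and let $Y_s$ be the flow of an LDF $\xi_s\in\mathcal C(\varepsilon/\lambda)$ with $\varepsilon\le1$. For every spatial tensor field $g\in\mathcal C(A)$,*

$$
(Y_s)_*g-g\in\mathcal C(\varepsilon A).
$$

*The deformed state satisfies $v_s-v\in\mathcal C(\varepsilon\mu/\lambda)$ and $h_s-h\in\mathcal C(\varepsilon\nu/\lambda)$.*

*Proof.* The three differences vanish at $s=0$. Each solves an equation $(\partial_s+\mathcal L_\xi)u=\text{source}$. By (B.1), the sources are

$$
-\mathcal L_\xi g,\qquad D_t\xi-\xi\cdot\nabla v,\qquad D_B\xi-\xi\cdot\nabla h ,
$$

and they have the stated amplitudes. The zeroth-order part of $\mathcal L_\xi$ lies in $\mathcal C(\varepsilon)$. Apply Lemma A.1(iv). ∎

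The next proof uses the structure of commutators with transport operators that underlies the time regularity of particle paths [5, 7].

**Lemma A.4 (Spatial operators).** *Let $U$ have type $(\lambda,\mu,\nu)$, with $\lambda\ge2$.*

*(a) Let $k$ be a Gevrey function on $\mathbb R^3$ supported in a fixed ball. Convolution with $\ell^{-3}k(\cdot/\ell)$ preserves $\mathcal C(A)$, uniformly for $0<\ell\le1$.*

*(b) For a vector field $f$ with zero mean, put $\mathcal Rf=\nabla u+(\nabla u)^T-(\operatorname{div}u)\mathrm{Id}$, where $u=\Delta^{-1}f$. Then $\mathcal Rf$ is symmetric and $\operatorname{div}\mathcal Rf=f$. If $f=\operatorname{div}\mathcal C(A)+\mathcal C(A)$, then $\mathcal Rf\in\mathcal C(A\log\lambda)$.*

*Proof.* (a) Each frame field has the form $X=c\,\partial_t+u_X\cdot\nabla$, with $c$ constant and $\nabla u_X\in\mathcal C(1)$. On the set $\{(t,x,x'):|x-x'|<K\ell\}$ consider the doubled frame

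$$
\tilde X=c\,\partial_t+u_X(t,x)\cdot\nabla_x+u_X(t,x')\cdot\nabla_{x'} .
$$

For a composition $W$ of frame fields,

$$
\tilde W\tilde X(x-x')=(Wu_X)(t,x)-(Wu_X)(t,x').
$$

Since $\nabla(Xg)=(X+(\nabla u_X)^T)\nabla g$, Lemma A.1(ii) bounds $\nabla Wu_X$ by $K^{n+1}n!^2$ when $W$ has length $n$. So $(x-x')/\ell\in\mathcal C(1)$ in the doubled frame. For $f\in\mathcal C(A)$ it follows that

$$
F=k\big((x-x')/\ell\big)f(t,x')\in\mathcal C(A).
$$

Integration by parts gives

$$
X\int F\,dx'=\int\big(\tilde X+\operatorname{div}u_X(t,x')\big)F\,dx' .
$$

Iterate this identity and use Lemma A.1(ii). The domain of integration has volume $O(\ell^3)$, which proves (a).

(b) The symmetry and the identity $\operatorname{div}\mathcal Rf=f$ are direct computations. The periodic Green function is analytic away from the lattice. Near zero it differs from $-1/(4\pi|x|)$ by an analytic function. A Gevrey dyadic partition therefore writes $\nabla\Delta^{-1}$ as convolution with

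$$
\sum_{n\ge0}2^{-n}\cdot2^{3n}k_n(2^nx),
$$

where the $k_n$ are uniformly Gevrey and supported in a fixed ball.

By (a), the $n$th term maps $\mathcal C(A)$ into $\mathcal C(2^{-n}A)$. It maps $\operatorname{div}\mathcal C(A)$ into $\mathcal C(A\min\{1,2^{-n}\lambda\})$, by placing the divergence either on the kernel or on the function. Summing over $n$ proves (b). ∎

## Appendix B. Identities for Deformations

Let $U_s=(Y_s)_*U$, where $Y_s$ is the flow of $\xi_s$. Differentiating the pushforward gives

$$
\begin{gathered}
\partial_s\rho=-\operatorname{div}(\rho\xi),\qquad \partial_sv=D_t\xi-\xi\cdot\nabla v,\\
\partial_sh=D_B\xi-\xi\cdot\nabla h,\qquad \partial_sB=\operatorname{curl}(\xi\times B),
\end{gathered}\tag{B.1}
$$

where all fields and operators are those of $U_s$. The operator $\partial_s+\xi\cdot\nabla$ commutes with $D_t$. Hence $(\partial_s+\xi\cdot\nabla)D_tv=D_t^2\xi$, and so

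$$
\partial_s(\rho D_tv)+\operatorname{div}(\rho D_tv\otimes\xi)=\rho D_t^2\xi .\tag{B.2}
$$

We identify spatial one-forms with vector fields. For a one-form $A$ write

$$
\mathcal L_uA=u\cdot\nabla A+(\nabla u)^TA,\qquad \mathcal D_t=\partial_t+\mathcal L_v .
$$

Let $A\times\nabla u$ be the matrix with rows $A\times\nabla u^i$. For $m=\operatorname{curl}A$ we have

$$
\operatorname{curl}\mathcal L_uA=\operatorname{div}(m\otimes u-u\otimes m),\qquad \operatorname{div}(A\times\nabla u)=m\cdot\nabla u=\operatorname{div}(u\otimes m).
$$

Therefore

$$
\partial_tm+\operatorname{div}(m\otimes u+u\otimes m)=\operatorname{curl}(\partial_t+\mathcal L_u)A+2\operatorname{div}(A\times\nabla u).\tag{B.3}
$$

A curl is the divergence of an antisymmetric matrix with the same entries, and we count it as such.

The next lemma is the version, for the measure $\rho\,dx$, of the path identities in [14, Appendix A]. Its linear part is the displacement form of the linearized momentum equation [12].

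**Lemma B.1 (Mass-preserving deformations).** *Let $Y_s$ be the flow of $\xi=\rho^{-1}\operatorname{curl}\Theta$, with $\Theta$ independent of $s$, and let $U'=(Y_1)_*U$. Then $\rho'=\rho$. The increments $w=v'-v$ and $b=B'-B$ satisfy $\rho w=\operatorname{curl}A_w$ and $b=\operatorname{curl}A_b$, where*

$$
A_w=\int_0^1(Y_s)_*\mathcal D_t\Theta\,ds,\qquad A_b=\int_0^1(Y_s)_*\mathcal L_h\Theta\,ds .\tag{B.4}
$$

*Moreover,*

$$
\begin{aligned}
\mathcal M(U')-\mathcal M(U)={}&\operatorname{curl}(\mathcal D_tA_w-\mathcal L_BA_b)+2\operatorname{div}(A_w\times\nabla v-A_b\times\nabla B)\\
&+\operatorname{div}(\rho w\otimes w-b\otimes b)\\
&+\nabla\big(\operatorname{div}(A_b\times B)+A_b\cdot\operatorname{curl}B+\tfrac12|b|^2\big),
\end{aligned}\tag{B.5}
$$

$$
\mathcal E(U')-\mathcal E(U)=\int A_w\cdot\operatorname{curl}v+A_b\cdot\operatorname{curl}B+\tfrac12\rho|w|^2+\tfrac12|b|^2 .\tag{B.6}
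$$

*Proof.* The flow preserves $\rho\,dx$, because $\operatorname{div}(\rho\xi)=0$. For $X=D_t$ or $X=D_B$ we have

$$
(Y_1)_*X-X=\int_0^1(Y_s)_*[X,\xi]\,ds .
$$

Contraction with $\rho\,dx$ turns $\xi$ into the two-form $d\Theta$. The operators $\mathcal D_t$, $\mathcal L_h$ and $(Y_s)_*$ commute with $d$. The first two annihilate $\rho\,dx$, and the third preserves it. So the same contraction turns $(Y_s)_*[X,\xi]$ into $d\,(Y_s)_*\mathcal D_t\Theta$ or $d\,(Y_s)_*\mathcal L_h\Theta$. This proves (B.4).

For (B.5), expand $\mathcal M(U')$ and apply (B.3) to the terms linear in $\rho w$ and in $b$. For the magnetic pressure use

$$
B\cdot\operatorname{curl}A_b=\operatorname{div}(A_b\times B)+A_b\cdot\operatorname{curl}B .
$$

Formula (B.6) follows by expanding the energy and integrating by parts. ∎
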